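# Hodge theory and the signature theorem for the Weil–Petersson metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weil–Petersson Hodge Laplacian on $\mathcal M_{g,n}$ is essentially self-adjoint for all $g$ and $n$, as are the natural twisted Dirac operators and their squares. The spectra are discrete and satisfy Weyl's law with Hörmander's remainder. We identify the kernels with coherent cohomology of the Deligne–Mumford compactification and prove an index formula with explicit contributions from all boundary strata. A special case is the Weil–Petersson signature theorem proposed by Mazzeo and Swoboda.

## 1. Introduction

Let $M=\mathcal M_{g,n}=\mathcal T/\Gamma$ be the moduli orbifold, of complex dimension $d=3g-3+n\ge1$, with its Weil–Petersson (WP) metric. The metric is incomplete. Its completion is the Deligne–Mumford compactification $\overline M$, and normal to each boundary divisor it looks like the horn $dr^2+r^6d\theta^2$.

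Mazzeo and Swoboda [MS] established an asymptotic expansion of this metric away from crossings of divisors, and Melrose and Zhu [MZ] treated the crossings. The motivation given in [MS] is a programme begun in [JMMV]: decide whether the natural elliptic operators on $M$ need boundary conditions, develop their spectral and index theory, and prove a signature theorem. The best previous results known to me are the following.

* Ji, Mazzeo, Müller and Vasy [JMMV] proved that the *scalar* Laplacian on $\mathcal M_g$ is essentially self-adjoint, with discrete spectrum and a Weyl law with remainder $o(\lambda^{2d})$.
* Gell-Redman and Swoboda [GS] treated the Hodge Laplacian on cusp edge spaces with *one* singular stratum. On such spaces, Liu [Li] proved a signature formula, and an index formula for Dirac operators with invertible boundary family. Boundary divisors cross whenever $d\ge2$, so among the $\mathcal M_{g,n}$ this setting includes only $\mathcal M_{1,1}$ and $\mathcal M_{0,4}$.
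* Saper [Sa] identified the $L^2$ de Rham cohomology of $\mathcal M_g$ with $H^*(\overline{\mathcal M}_g)$.
* Liu, Sun and Yau proved that the WP metric on $\mathcal M_g$ is good in Mumford's sense and, with Ji, obtained a Gauss–Bonnet theorem; see [LSY].

This paper carries out the programme for every $\mathcal M_{g,n}$.

### The operators

Let $K$ be the canonical bundle. We consider Hermitian holomorphic bundles $E=V\otimes F$ on $M$ of the following kind.

* $V$ is a tensor bundle: it is associated with the holomorphic cotangent bundle by a finite-dimensional unitary representation of $U(d)$.
* The pullback of $F$ to $\mathcal T$ is a finite orthogonal sum of copies of $K^s$, where $s\in\{0,\frac12\}$.

Thus $F$ is any flat unitary bundle when $s=0$. Finite covers of $M$ are included by taking direct images.

A *twist circle* of a simple closed curve $\alpha$ is an orbit of its Fenchel–Nielsen twist flow, closed up by the Dehn twist. We call $E$ **admissible** if either $s=0$, or $s=\frac12$ and the eigenvalues of the holonomy of $F$ around twist circles stay away from $1$ as $\ell_\alpha\to0$. Put
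$$D=\sqrt2(\bar\partial+\bar\partial^*)\quad\text{on}\quad \mathcal E=\Lambda^{0,*}\otimes E .$$
For $E=\Lambda^{*,0}$, the operator $D^2$ is the Hodge Laplacian. The case $s=\frac12$ includes the spin Dirac operator of a finite cover whose spin structure bounds on the twist circles.

**Theorem A.** *Let $E$ be admissible. Then $D$ and $D^2$ are essentially self-adjoint on $C_c^\infty(M,\mathcal E)$ and have discrete spectrum. The number of eigenvalues at most $\lambda^2$ of $D^2$ on $(0,q)$-forms is*
$$\mathcal N(\lambda)=\binom dq\operatorname{rk}E\;\frac{\operatorname{vol}M}{(4\pi)^d\,d!}\,\lambda^{2d}+O(\lambda^{2d-1}).$$

In the Weyl law, $\operatorname{vol}M$ is the volume of a fundamental domain. If an involution acts trivially on $\mathcal T$, we first replace $E$ by its invariant part. The remainder estimate is new even for functions.

**Theorem B.** *Let $E$ be admissible. The locally square-integrable holomorphic sections of $E$ form a vector bundle $\overline E$ on the orbifold $\overline M$. The space of $L^2$ harmonic $E$-valued $(0,q)$-forms is isomorphic to $H^q(\overline M,\overline E)$. In particular, the $L^2$ harmonic $(p,q)$-forms compute $H^q(\overline M,\Omega^p)$.*

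### The signature theorem

A *stratum* $S\subset\overline M$ is the locus of curves of one topological type, and $M$ itself counts as a stratum. Each stratum is a finite quotient of a product of moduli spaces and has its own WP metric. Locally its normal bundle is a sum of lines $N_j$, one for each node.

The line $N_j$ is the product of the tangent lines to the two branches at the node. Give it the *cusp norm*, for which the canonical hyperbolic cusp coordinates have differentials of length one. Its Chern form $x_j$ is $-\frac43$ times the sum of the Takhtajan–Zograf forms of the two cusps [W3].

A *sector* $Z$ is a connected component of the orbifold of pairs $(C,h)$, with $C$ in a given stratum $S$ and $h\in\operatorname{Aut}C$. Integrals over $Z$ are orbifold integrals. For each cycle $c$ of $h$ on the set of nodes, let

* $\nu_c$ be its length;
* $\zeta_c$ be the eigenvalue of $h^{\nu_c}$ on $N_j$, for $j\in c$;
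* $x_c=\sum_{j\in c}x_j$.

Let $\lambda_i$ be the eigenvalues of $h$ on $T^{1,0}S|_Z$, and let $u_i$ be the corresponding Chern roots of the WP curvature. Put
$$\mathbf L_h(S)=\prod_{\lambda_i=1}u_i\coth u_i\prod_{\lambda_i\ne1}\frac{\lambda_ie^{2u_i}+1}{\lambda_ie^{2u_i}-1}.$$
For $h=1$ this is the Hirzebruch form $\mathbf L(S)$.

**Theorem C.** *Let $d$ be even. The signature of the intersection form on $L^2$ harmonic $d$-forms equals the signature of $\overline M$, and*
$$\operatorname{sign}_{L^2}M=\sum_Z\int_Z\mathbf L_h(S)\prod_{c:\ \nu_c\ \mathrm{odd}}\left(\frac{\zeta_ce^{2x_c}+1}{\zeta_ce^{2x_c}-1}-\frac{\delta_{\zeta_c,1}}{x_c}\right).\tag{1}$$
*All the integrals converge absolutely.*

The terms with $h=1$ are
$$\int_M\mathbf L(M)+\sum_{S\ne M}\int_S\mathbf L(S)\prod_j\Big(\coth x_j-\frac1{x_j}\Big).\tag{2}$$
The factors attached to the nodes play the role of the Bismut–Cheeger eta forms in [Li]. The remaining terms of (1) are orbifold corrections. Theorem D in §5 gives the corresponding index formula for every admissible $E$.

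The main analytic difficulty is that essential self-adjointness is borderline: it requires the full Hardy potential $1/r^2$, while the curvature term on forms is as negative as $-6/r^2$. The key observation (Lemma 1) is that the holonomy around twist circles absorbs this curvature term. The absorption works one curve at a time, so crossings of divisors cause no loss.

## 2. Known estimates

Constants may depend on $g$, $n$ and $E$. For a simple closed geodesic $\alpha$, put
$$r_\alpha=(2\pi\ell_\alpha)^{1/2},\qquad e_\alpha=\operatorname{grad}r_\alpha .$$
Call $\alpha$ *short* if $r_\alpha<\varepsilon$, for a small fixed $\varepsilon$. Short geodesics are disjoint, so there are at most $d$ of them. Let $I_\alpha$ be the endomorphism equal to the complex structure $J$ on $\operatorname{span}(e_\alpha,Je_\alpha)$ and to zero on its orthogonal complement.

We use three estimates of Wolpert. They hold uniformly on $\mathcal T$ for short $\alpha,\beta$:
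$$\langle e_\alpha,e_\beta\rangle=\delta_{\alpha\beta}+O(r_\alpha^3r_\beta^3),\qquad\langle e_\alpha,Je_\beta\rangle=0,\tag{3}$$
$$\nabla_Xe_\alpha=\frac3{r_\alpha}\langle X,Je_\alpha\rangle Je_\alpha+O(r_\alpha^3|X|),\tag{4}$$
$$R(X,Y)=\sum_{\alpha\ \mathrm{short}}\frac6{r_\alpha^2}\langle I_\alpha X,Y\rangle I_\alpha+O(|X||Y|).\tag{5}$$

For (3) and (4) see [W1]. Estimate (3) holds more generally for disjoint or equal geodesics of bounded length.

Estimate (5) restates the main theorem of [W2]. The $e_\alpha$ of a Bers pants decomposition form a complex frame uniformly equivalent to a unitary one. In that frame all curvature components are bounded, except those with four equal indices. These correspond to holomorphic sectional curvature $-3/(\pi\ell_\alpha)+O(\ell_\alpha)$. Together with (3), this gives (5).

By twist–length duality [W4], the vector field
$$T_\alpha=c_0r_\alpha^3Je_\alpha,\qquad c_0=(2\pi)^{-3},$$
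generates the twist flow $\varphi_t$, normalized so that $\varphi_{2\pi}$ is the Dehn twist. This flow is Hamiltonian and preserves $r_\alpha$ and the volume.

Near a stable curve we use polydisc charts with coordinates $(z_j,y_\mu)$, where $z_j=0$ is the boundary branch of the node $j$. We choose them so that the automorphism group permutes the $z_j$ up to roots of unity and acts linearly on the $y_\mu$. With $t_j=-\log|z_j|\ge1$, Masur's estimate ([Ma]; see also [MZ]) is
$$g_{WP}\asymp\sum_jt_j^{-3}\Big|\frac{dz_j}{z_j}\Big|^2+\sum_\mu|dy_\mu|^2,\qquad r_j^2\asymp t_j^{-1}.\tag{6}$$
In particular, smooth functions on $\overline M$ have bounded WP gradient.

Finally, let $\rho=\min(\varepsilon,\min_\alpha r_\alpha)$. By Mumford's criterion, the sets $\{\rho\ge\delta\}\subset M$ are compact.

## 3. The Hardy inequality and self-adjointness

Skew-Hermitian endomorphisms of the tangent space act on $\mathcal E$, and the curvature of $\mathcal E$ is the image of $R$ under this action.

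The endomorphism $I_\alpha$ acts on $E$ as $-i(k_\alpha+s)$, where $k_\alpha$ is a Hermitian endomorphism of $V$ with integer eigenvalues. For example, $\partial r_\alpha$ has weight $k_\alpha=1$. On $\Lambda^{0,*}$ it acts as $i\sigma_\alpha$, where $\sigma_\alpha$ is the projection onto forms divisible by $\bar\partial r_\alpha$.

For $\hat e=e_\alpha/|e_\alpha|$, Clifford multiplication satisfies $c(\hat e)c(J\hat e)=-i(1-2\sigma_\alpha)$. The Lichnerowicz formula and (5) therefore give
$$D^2=\nabla^*\nabla-\sum_{\alpha\ \mathrm{short}}\frac{6w_\alpha}{r_\alpha^2}+O(1),\qquad w_\alpha=(1-2\sigma_\alpha)(k_\alpha+s-\sigma_\alpha).\tag{7}$$

**Lemma 1.** *If $\varepsilon$ is small, then for every smooth section $u$ of $\mathcal E$ and every twist circle of a short curve $\alpha$,*
$$\int_0^{2\pi}\Big(|\nabla_{Je_\alpha}u|^2-\frac6{r_\alpha^2}\langle w_\alpha u,u\rangle\Big)dt\ge-C\int_0^{2\pi}|u|^2dt .$$

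*Proof.* We drop the index $\alpha$. The function $r$ is constant on the circle. By (3) and (4),
$$\nabla T=3c_0r^2I+O(r^6),\qquad\nabla_TI=O(r^6).$$
The second estimate holds because $\nabla_Te$ is a multiple of $Je$ up to $O(r^6)$.

Let $P_t$ be parallel transport along the orbit, and let $I_0$ be the initial value of $I$. Then $P_t^{-1}IP_t=I_0+O(r^6)$. Since $\nabla_T(d\varphi_tX)=\nabla_{d\varphi_tX}T$, the matrix $B_t=P_t^{-1}d\varphi_t$ solves
$$B'=(3c_0r^2I_0+O(r^6))B,\qquad B_0=1.$$
Hence
$$P_t\exp(3c_0r^2tI_0)=d\varphi_t\,(1+O(r^6)),\qquad0\le t\le2\pi .$$
The left side transports a unitary frame along the orbit. The map $\varphi_{2\pi}$ is the holomorphic isometry that closes the orbit, so this frame closes up to a unitary matrix $e^{A}$ with $A=O(r^6)$. Multiplying by $e^{-tA/2\pi}$ gives a periodic unitary frame in which
$$\nabla_T=\partial_t+3c_0r^2I_0+O(r^6),\qquad I=I_0+O(r^6).$$

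On $\mathcal T/\langle\varphi_{2\pi}\rangle$ write $F=K^s\otimes F_0$ with $F_0$ flat. If $s=\frac12$, use the square root of $K$ whose holonomy is near $1$. The holonomy of $F_0$ has eigenvalues $e^{-2\pi ib}$ with $b\in[0,1)$. Only finitely many $b$ occur, because there are finitely many $\Gamma$-orbits of curves. If $s=\frac12$, admissibility says that $b\ne0$.

In the induced frame of $\mathcal E$, up to $O(r^6)$, the operator $-i\nabla_T$ acts on the $m$th Fourier mode with eigenvalues
$$m+b-3c_0r^2(k+s-\sigma).$$

If $s=\frac12$, these are bounded away from zero. Thus $\|\nabla_{Je}u\|^2\ge cr^{-6}\|u\|^2$, which suffices.

If $s=0$, their modulus is at least $3c_0r^2|w|$. Indeed, equality holds when $m+b=0$, and otherwise the modulus is bounded below by a constant. Dividing by $c_0r^3$ and squaring gives
$$\|\nabla_{Je}u\|^2\ge9r^{-2}\|wu\|^2-C\|u\|^2 .$$
The eigenvalues of $w$ are integers, so $9w^2-6w\ge0$. ∎

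**Proposition 2 (Hardy inequality).** *For $u\in C_c^\infty(M,\mathcal E)$,*
$$\|Du\|^2\ge\int_M\Big(\sum_{\alpha\ \mathrm{short}}\frac1{r_\alpha^2}-C\Big)|u|^2.\tag{8}$$

*Proof.* Choose a smooth $\chi$ supported in $[0,\varepsilon)$, with $0\le\chi(r)\le1-r^2$ there and $\chi=1-r^2$ near $0$. Put $\chi_\alpha=\chi(r_\alpha)$. Then $(1-\chi^2)/r^2$ and $\chi'/r$ are bounded.

By (3), the Gram matrix of the vectors $e_\alpha,Je_\alpha$ is at most the diagonal matrix with entries $1+Cr_\alpha^6$. For small $\varepsilon$ it follows that
$$|\nabla u|^2\ge\sum_\alpha\chi_\alpha^2\big(|\nabla_{e_\alpha}u|^2+|\nabla_{Je_\alpha}u|^2\big).$$
Insert this in (7), and replace $w_\alpha/r_\alpha^2$ by $\chi_\alpha^2w_\alpha/r_\alpha^2$ at a bounded cost. Unfold the sum over each $\Gamma$-orbit of curves to an integral over $\mathcal T/\operatorname{Stab}\alpha$.

On that space the twist flow is a volume-preserving circle action that fixes $\chi_\alpha$. By Lemma 1, the angular and curvature terms together contribute at least $-C\|u\|^2$.

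For the radial term, (4) gives $\operatorname{div}e=3/r+O(r^3)$. Expanding $|\nabla_eu+u/r|^2\ge0$ and integrating by parts, we get
$$\int\chi^2|\nabla_eu|^2\ge\int\Big(\operatorname{div}\frac{\chi^2e}{r}-\frac{\chi^2}{r^2}\Big)|u|^2\ge\int_{r<\varepsilon}\Big(\frac1{r^2}-C\Big)|u|^2 .$$
Summing over the orbits of curves proves (8). ∎

### Self-adjointness and discreteness

We use the Agmon-type argument of Nenciu and Nenciu [NN]. By (3), $|d\rho|^2\le1+C\rho^6$. So (8) gives a constant $C_1>0$ such that
$$\|Dv\|^2+C_1\|v\|^2\ge\int\big(1+\rho^{-2}|d\rho|^2\big)|v|^2$$
for all compactly supported Lipschitz sections $v$.

Suppose that $u\in L^2$ and $(D^2+C_1)u=0$. Then $u$ is smooth, and for real compactly supported Lipschitz $f$,
$$\|D(fu)\|^2+C_1\|fu\|^2=\int|df|^2|u|^2 .$$
Take $f=0$ for $\rho\le\delta$, $f=2(\rho-\delta)$ for $\delta\le\rho\le2\delta$, and $f=\rho$ for $\rho\ge2\delta$. Then
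$$\|fu\|^2\le\int\big(|df|^2-f^2\rho^{-2}|d\rho|^2\big)|u|^2\le C\int_{\rho\le2\delta}|u|^2 .$$
Letting $\delta\to0$ gives $u=0$. Hence the nonnegative operator $D^2$ is essentially self-adjoint.

So is $D$, because $Du=\pm i\sqrt{C_1}\,u$ implies $(D^2+C_1)u=0$. The same reasoning applies to $d+d^*$.

By (8),
$$\int_{\rho<\delta}|u|^2\le C\delta^2(\|Du\|^2+\|u\|^2)$$
on the domain of $D$. Together with Rellich's theorem on compact sets, this shows that the domain embeds compactly in $L^2$. This proves Theorem A apart from the Weyl law, which is proved in §7.

## 4. Proof of Theorem B

The local argument follows the Fourier method of Zucker [Zu]; compare [Sa].

On a punctured chart write $F=K^s\otimes F_0$, where $K^s$ is generated by the $s$th power of $\bigwedge dz_j/z_j\wedge\bigwedge dy_\mu$. The fundamental group is abelian, so $F_0$ is an orthogonal sum of flat lines. Each line has a multivalued flat unit section $\phi$ such that $\prod z_j^{b_j}\phi$ is single-valued, for some $b_j\in[0,1)$.

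A weight basis of the representation defining $V$, together with the coframe $(dz_j/z_j,dy_\mu)$, gives a frame of $V\otimes K^s$. Let $v$ be a member of this frame, and let $k_j$ be its $V$-weight with respect to $dz_j/z_j$. Put
$$\xi=\prod_jz_j^{a_j}\;v\otimes\phi,\qquad a_j=\begin{cases}1&\text{if }b_j=0\text{ and }k_j\ge1,\\ b_j&\text{otherwise.}\end{cases}\tag{9}$$
By (6), the $\xi$ form a holomorphic frame of $E$ that is uniformly equivalent to an orthogonal frame, and
$$|\xi|^2\asymp\prod_j|z_j|^{2a_j}t_j^{3(k_j+s)}.$$

The integral $\int^\infty e^{-2(m+a)t}t^{3(k+s)-3}dt$, with $m\in\mathbb Z$, is finite exactly when $m\ge0$. Laurent expansion therefore shows that the $\xi$ freely generate the sheaf $\overline E$ of $L^2$ holomorphic sections. For $E=\Lambda^{p,0}$ we have $a_j=k_j\in\{0,1\}$, so $\overline E=\Omega^p_{\overline M}$.

Let $\mathcal A^q$ be the sheaf on $\overline M$ of $E$-valued $(0,q)$-forms $u$ on $M$ such that $u$ and $\bar\partial u$ are locally $L^2$ up to the boundary. These sheaves are fine, since smooth cutoffs on $\overline M$ have bounded gradient. We claim that they resolve $\overline E$. By averaging over the local finite group, it suffices to treat a single $\xi$ on a polydisc, with the product metric (6).

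*One variable.* Put $z=e^{-t+i\theta}$ and $\gamma=3(k+s)$, and note that $\gamma\ne1$. Expand in Fourier series and absorb the factor $e^{-at}$. The $\bar\partial$-equation becomes
$$f_m'+(m+a)f_m=g_m\qquad(t>t_0),$$
with data in $L^2(t^\gamma dt)$ and solution required in $L^2(t^{\gamma-3}dt)$.

If $m+a\ne0$, integrate against $e^{-(m+a)(t-t')}$, starting from $t_0$ when $m+a>0$ and from $\infty$ when $m+a<0$. By Schur's test, this operator is bounded on $L^2(t^\gamma dt)$ uniformly in $m$.

If $m+a=0$, integrate from $t_0$ when $\gamma<1$ and from $\infty$ when $\gamma>1$. The classical Hardy inequality bounds the solution in $L^2(t^{\gamma-2}dt)$.

So the maximal $\bar\partial$ is surjective. It has a bounded right inverse $G$ with $G\bar\partial=1-P$, where $P$ is the Bergman projection. The same is true on an unpunctured disc.

*Several variables.* Number all the coordinates $z_1,\dots,z_d$. Suppose that $u$ is a closed $L^2$ form of positive degree involving only $d\bar z_1,\dots,d\bar z_l$. Write $u=d\bar z_l\wedge u'+u''$, where $u'$ and $u''$ do not contain $d\bar z_l$. Closedness means that both are holomorphic in the later variables and that
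$$\bar\partial_{<l}u'=\partial u''/\partial\bar z_l,\qquad\bar\partial_{<l}u''=0 .$$
Apply $G$ and $P$ in the variable $z_l$. Testing against compactly supported functions of the other variables gives
$$u-\bar\partial(G_lu')=P_lu''.$$
The right side is a closed $L^2$ form involving only $d\bar z_1,\dots,d\bar z_{l-1}$. Induction on $l$ proves the claim.

Thus the global maximal $L^2$ complex has cohomology $H^*(\overline M,\overline E)$. The operator $\sqrt2(\bar\partial_{\max}+(\bar\partial_{\max})^*)$ is a self-adjoint extension of $D$, so it equals the closure of $D$. It has discrete spectrum, so its kernel represents this cohomology. By essential self-adjointness of $D^2$, that kernel consists of all $L^2$ solutions of $D^2u=0$. ∎

## 5. The index formula

Let $S$ be a stratum with $m$ nodes. Form $V_S$ from $T^*S\oplus\mathbb C^m$ in the same way that $V$ is formed from $T^*M$. Automorphisms permute the basis of $\mathbb C^m$. Decompose $V_S=\bigoplus V_k$ into weight spaces for $U(1)^m$, and decompose $\overline F|_S=\bigoplus F_b$ by the monodromy exponents $b=(b_j)$. Put
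$$E_{S,a}=\bigoplus V_k\otimes F_b\otimes\bigotimes_jN_j^{\,b_j-a_j},$$
where the sum is over the pairs $(k,b)$ that give $a=(a_j)$ in (9).

Let $\Theta$ be $i/2\pi$ times the WP curvature of $S$. It acts on $E_{S,a}$ through the representation defining $V\otimes K^s$. With the notation of §1, put
$$\operatorname{Td}_h(S)=\prod_{\lambda_i=1}\frac{u_i}{1-e^{-u_i}}\prod_{\lambda_i\ne1}\frac1{1-\lambda_i^{-1}e^{-u_i}},\qquad\eta_a(\zeta,x)=\frac{e^{-ax}}{1-\zeta^{-1}e^{-x}}-\frac{\delta_{\zeta,1}}x .$$

**Theorem D.** *For admissible $E$, the index of $D$ from even to odd forms is*
$$\operatorname{ind}D=\sum_Z\int_Z\operatorname{Td}_h(S)\sum_a\operatorname{tr}\big(he^\Theta\mid E_{S,a}\big)\prod_c\eta_{a_c}(\zeta_c,x_c).\tag{10}$$
*Here $a$ ranges over the exponent vectors that are constant on each cycle $c$. All the integrals converge absolutely.*

By Theorem B, the index is $\chi(\overline M,\overline E)$. Kawasaki's Riemann–Roch theorem [Ka] states that
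$$\chi(\overline M,\overline E)=\sum_Y\int_Y\operatorname{Td}_h(T\overline M)\operatorname{ch}_h(\overline E).\tag{11}$$
Here $Y$ runs over the components of the orbifold of all pairs $(C,h)$ with $C\in\overline M$. Any smooth connections may be used, and $\operatorname{ch}_h=\operatorname{tr}(he^{iR/2\pi})$.

We will construct connections for which the integrand of (11) splits exactly into contributions from the strata, and then compare them with the WP connections. In this section, "smooth" refers to the complex orbifold $\overline M$. We write $T_{\log}$ and $\Omega_{\log}$ for its logarithmic tangent and cotangent bundles.

### Step 1. Splitting near the boundary

From now on, count nodes among the short curves. The pairs $(C,j)$ with $j$ short on $C$ form an orbifold $U$, étale over $\overline M$. In $U$, the locus where $j$ is a node is a smooth compact divisor. Objects with a subscript $j$ are defined on $U$. This takes care of self-intersections of the boundary.

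Choose a smooth Hermitian metric on the line bundle of this divisor, with canonical section $s_j$, and put
$$\vartheta_j=\partial\log|s_j|^2=\frac{dz_j}{z_j}+\text{smooth}.$$

After decreasing $\varepsilon$, there are smooth sections $v_j$ of $T_{\log}$ such that

* $\vartheta_i(v_j)=\delta_{ij}$ whenever $i$ and $j$ are both short;
* $v_j$ is locally $z_j$ times a smooth vector field.

To construct them, take in each small chart the frame dual to $(\vartheta_j,dy_\mu)$. The second property holds because $(z_j\vartheta_j,dy_\mu)$ is a smooth coframe. Cover $\overline M$ by finitely many such charts, and decrease $\varepsilon$ until every short curve in a chart is one of its coordinate branches. Both properties are affine, so the local choices can be patched by a partition of unity.

Near a given stable curve, put $\gamma_\mu=dy_\mu-\sum_jv_j(y_\mu)\vartheta_j$, summing over its nodes. These forms are smooth and annihilate the $v_j$, and $(\vartheta_j,\gamma_\mu)$ is a frame of $\Omega_{\log}$. Declare these frames parallel and patch again, decreasing $\varepsilon$ once more. This gives a smooth connection $\nabla^0$ on $\Omega_{\log}$ for which $\vartheta_j$ and $v_j$ are parallel wherever $j$ is short.

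### Step 2. A connection on $\overline E$

Build sections $\tilde\xi$ as in (9), using the frame $(\vartheta_j,\gamma_\mu)$. We claim that they form a smooth frame of $\overline E$.

For any subset of the nodes, multiply the corresponding members of $(\vartheta_j,\gamma_\mu)$ and of $(dz_j/z_j,dy_\mu)$ by $z_j$. The results are smooth frames of one and the same bundle. Consequently, in $V\otimes K^s$, the transition entry from weight $k$ to weight $k'$ is smoothly divisible by $\prod z_j^{\max(k_j'-k_j,0)}$. For fixed $b$ we have $a_j'-a_j\le\max(k_j'-k_j,0)$. So the transitions between the $\xi$ and the $\tilde\xi$ are smooth in both directions, as claimed.

Over $M$, the connection $\nabla^0$ and the flat connection on $F_0$ induce a connection on $E$, also written $\nabla^0$. The parallel projections $\vartheta_j\otimes v_j$ define weight operators $k_j$, and the local monodromies define operators $b_j$. Formula (9) then defines commuting parallel endomorphisms $a_j$.

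Choose a smooth compactly supported cutoff $\chi_j$ on $U$, equal to $1$ near the nodal divisor. Put
$$\nabla^1=\nabla^0-\sum_j\chi_j\vartheta_j\,a_j,\qquad\tau_j=\frac i{2\pi}d(\chi_j\vartheta_j).$$
In the frame $\tilde\xi$, the connection matrix of $\nabla^0$ is $\sum a_j\,dz_j/z_j$ plus a smooth matrix. Hence $\nabla^1$ is a smooth connection on $\overline E$. The normalized curvatures satisfy
$$\Theta^1=\Theta^0-\sum_ja_j\tau_j .\tag{12}$$
By the Poincaré–Lelong formula, $\tau_j$ extends to a smooth Thom form of the nodal divisor, and it restricts there to a Chern form of $N_j$.

Apply this construction to $E=\Lambda^{1,0}$ and dualize. We obtain a connection on $T\overline M$ which splits as a sum of lines with Chern forms $\tau_j$ and the bundle $\bigcap_j\ker\vartheta_j$ with connection $\nabla^0$.

### Step 3. Expanding the integrand

At a point $(C,h)$ of $Y$, the automorphism $h$ permutes the short curves. For each cycle $c$, define $\nu_c$ and $\zeta_c$ as before, using the lines just constructed. The forms $\tau_j$ with $j\in c$ restrict to a single form $\tau_c$ on $Y$. Put $x_c'=\nu_c\tau_c$. In linear coordinates there are two cases.

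* If $\zeta_c\ne1$, then $z_j=0$ on $Y$ for $j\in c$. The lines of $c$ contribute $(1-\zeta_c^{-1}e^{-x_c'})^{-1}$ to $\operatorname{Td}_h$.
* If $\zeta_c=1$, the $z_j$ with $j\in c$ restrict to multiples of one coordinate on $Y$, and $\tau_c$ is a Thom form of its zero set. The lines of $c$ contribute $\tau_c/(1-e^{-x_c'})$.

By (12), the part of $\operatorname{ch}_h$ with exponents $a$ carries the factor $\prod_ce^{-a_cx_c'}$. Exponent vectors not fixed by $h$ contribute no trace. For each cycle of the second kind, use the identity
$$\frac{\tau_c\,e^{-a_cx_c'}}{1-e^{-x_c'}}=\frac1{\nu_c}+\tau_c\,\eta_{a_c}(1,x_c').$$
The constant $1/\nu_c$ does not depend on $a_c$. It equals $\operatorname{Td}_h$ of the flat bundle spanned by the $v_j$ with $j\in c$. Multiplying out, the integrand of (11) becomes
$$\sum_{\mathcal C}\Big(\prod_{c\in\mathcal C,\ \zeta_c=1}\tau_c\Big)\Phi_{\mathcal C},\qquad\Phi_{\mathcal C}=\operatorname{Td}_h(H_{\mathcal C})\sum_a\operatorname{tr}\big(he^{\Theta^0}\mid\overline E_a\big)\prod_{c\in\mathcal C}\eta_{a_c}(\zeta_c,x_c').$$
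Here $\mathcal C$ runs over the sets of cycles containing every cycle of the first kind. The bundle $H_{\mathcal C}\subset T_{\log}$ is the common kernel of the $\vartheta_j$ for the curves in $\mathcal C$. The bundle $\overline E_a$ is a joint eigenbundle of the $a_j$ for those curves only.

The form $\Phi_{\mathcal C}$ is defined wherever the curves in $\mathcal C$ are short. It is a constant-coefficient polynomial in the $x_c'$ and the Chern forms of the $h$-eigenbundles of $H_{\mathcal C}$, so it is closed. The Thom forms therefore reduce its integral to the locus where all curves in $\mathcal C$ are nodes.

The components of these loci are the normalized closures $\overline Z$ of the sectors. Each sector occurs once, since a pair $(C,h)$ determines both $Y$ and the set of cycles of its nodes. On $\overline Z$, the bundle $H_{\mathcal C}$ is the logarithmic tangent bundle of the normalized closure $\overline S$, and $\overline E_a\cong E_{S,a}$.

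This proves (10) with smooth connections in place of the WP and cusp connections. The next lemma completes the proof.

### Step 4. Passing to the WP connections

For $Z=\mathcal M_g$, the following is a consequence of the goodness theorem of [LSY]. We give a direct proof that covers all sectors.

**Lemma 3.** *Any polynomial in the $x_j$ and the forms $\operatorname{tr}(h^i\Theta^l\mid TS)$ is absolutely integrable over $Z$. Its integral equals the corresponding characteristic number of the bundles $N_j$ and $T_{\log}\overline S$ on $\overline Z$.*

*Proof.* Pass to a finite étale cover on which the nodes are labelled. Let $\nabla$ be the Chern connection of the WP metric on $\Omega_{\log}\overline S$, or of the cusp norm on $N_j$. We measure endomorphisms with these Hermitian metrics. We measure forms with a Poincaré-type metric, meaning one that is locally equivalent to (6) with $t_j^{-2}$ in place of $t_j^{-3}$. Its restriction to $Z$ is again of this type, so it is complete and has finite volume.

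*(a) The coordinate frames are uniformly equivalent to orthogonal frames whose squared lengths are monomials in the $t_j$.*

For $\Omega_{\log}$ this is (6). For the cusp norm, take a holomorphic family of coordinate discs $|w|<1$ about a puncture. Lifting to the cusp cover gives a univalent self-map $f$ of the unit disc with $f(0)=0$, and $|\partial_w|=|f'(0)|\le1$. If $f'(0)$ tended to zero, Koebe's distortion theorem would force the hyperbolic length of $|w|=\frac12$ to zero. This contradicts the continuity of the hyperbolic metric away from the nodes. So $|\partial_w|\asymp1$.

*(b) The curvature of $\nabla$ is bounded.*

The Teichmüller metric is the Kobayashi metric, so it is dominated by a Poincaré-type metric. The functions $\log r_\alpha$ are uniformly Lipschitz for the Teichmüller metric. Thus (5) gives the claim for the WP curvature.

By [W3], the curvature of the cusp norm on a harmonic Beltrami differential $\mu$ is a constant times $\int_0^\infty\!\int_0^1|\mu|^2dx\,dy$, with the cusp normalized at infinity. For $y\ge1$, the Schwarz lemma gives $|\mu|\le Cy^2e^{-2\pi y}\|\mu\|_\infty$. So the integral is $O(\|\mu\|_\infty^2)$. Finally, $\|\mu\|_\infty$ is at most three times the Teichmüller norm, by the standard bound for the harmonic projection.

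*(c) There is a smooth connection $\nabla'$ of type $(1,0)$ with bounded curvature and bounded connection matrices in the coordinate frames.*

Patch the trivial connections of these frames. On $\Omega_{\log}$, the $dz_j/z_j$-components of the connection and curvature matrices lie in the ideal generated by $z_j$ and $dz_j$. They are therefore exponentially small in $t_j$, which compensates for $|dz_j/z_j|\asymp t_j^{3/2}$. All other components are bounded.

*(d) The difference $A=\nabla-\nabla'$ is in $L^2(Z)$.*

Let $e$ be a member of a coordinate frame, with $|e|^2\asymp\varpi$ for a monomial $\varpi$ in the $t_j$. Note that $d\log\varpi$ is bounded. Since $e$ is holomorphic, (b) gives
$$\operatorname{div}\operatorname{grad}|e|^2\ge c|\nabla e|^2-C|e|^2$$
for the product Poincaré metric in a chart of $Z$. Multiply by $f^2/\varpi$, where $f$ is a compactly supported cutoff, and integrate by parts. This gives
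$$\int f^2|\nabla e|^2/\varpi\le C\int(f^2+|df|^2).$$
Completeness, finite volume, (a) and (c) now give $A\in L^2\subset L^1$.

*(e) Transgression.*

The automorphism $h$ is parallel for both connections on $Z$. The difference of the two top-degree characteristic forms is $d\Psi$, where $\Psi$ is the usual transgression form. It is linear in $A$ and polynomial in the curvature $R_t$ of $\nabla'+tA$.

Each term of $\Psi$ has $\dim_{\mathbb C}Z$ factors, each of holomorphic degree at least one. Hence only the $(1,1)$-part of $R_t$ contributes. That part is $(1-t)R_0^{1,1}+tR_1$, which is bounded. Thus $\Psi$ and $d\Psi$ are integrable, and completeness gives $\int_Zd\Psi=0$. Absolute convergence follows from (b). ∎

This completes the proof of Theorem D.

## 6. The signature

*Proof of Theorem C.* The Lefschetz operator and its adjoint are bounded and commute with the Hodge Laplacian. They therefore preserve $L^2$ harmonic forms, and the usual proof of the Hodge index theorem gives
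$$\operatorname{sign}_{L^2}M=\sum_{p,q}(-1)^q\dim\mathcal H^{p,q}_{L^2}.$$
By Theorem B, this is the signature of the projective orbifold $\overline M$. It is also $\operatorname{ind}D$ for $E=\Lambda^{*,0}$.

For this bundle,
$$\bigoplus_aE_{S,a}=\Lambda^*T^*S\otimes\Lambda^*\Big(\bigoplus_jN_j^*\Big).$$
The determinant of $h$ on $\bigoplus_{j\in c}N_j^*$ is $(-1)^{\nu_c-1}\zeta_c^{-1}$. So a cycle $c$ contributes to (10) the factor
$$\eta_0+(-1)^{\nu_c-1}\zeta_c^{-1}\eta_1=\begin{cases}1,&\nu_c\text{ even},\\[4pt]\dfrac{\zeta_ce^{x_c}+1}{\zeta_ce^{x_c}-1}-\dfrac{2\delta_{\zeta_c,1}}{x_c},&\nu_c\text{ odd}.\end{cases}$$
The remaining factor is
$$\prod_{\lambda_i=1}u_i\coth\frac{u_i}2\prod_{\lambda_i\ne1}\frac{\lambda_ie^{u_i}+1}{\lambda_ie^{u_i}-1}.$$
Doubling all the $u_i$ and $x_c$ and dividing by $2^{\dim_{\mathbb C}Z}$ leaves the top-degree part unchanged. This gives (1). ∎

The terms in (2) can be evaluated explicitly. The bundle $\Omega_{\log}$ is the bundle of quadratic differentials with at most simple poles at the marked points. In the Grothendieck–Riemann–Roch formula for its $\operatorname{ch}_{2l}$ with $l\ge1$ [Ch], the $\kappa$, $\psi$ and boundary terms carry the Bernoulli values
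$$B_{2l+1}(2)=2l+1,\qquad B_{2l+1}(1)=0,\qquad B_{2l+1}(0)=0 .$$
Hence $\operatorname{ch}_{2l}(\Omega_{\log})=\kappa_{2l}/(2l)!$. Write
$$\log(u\coth u)=\sum_{l\ge1}c_lu^{2l}=\frac{u^2}3-\frac{7u^4}{90}+\cdots .$$
By Lemma 3, the stratum with dual graph $G$ contributes to (2) the number
$$\frac1{|\operatorname{Aut}G|}\int_{\prod_v\overline{\mathcal M}_{g_v,n_v}}\ \prod_v\exp\Big(\sum_lc_l\kappa_{2l}\Big)\prod_{\text{edges}}\Big(\frac1{\psi+\psi'}-\coth(\psi+\psi')\Big).$$

In genus zero there are no automorphisms, and the formula can be checked against the known Betti numbers.

| | $\int_M\mathbf L$ | one node | two nodes | total | alternating sum of even Betti numbers |
|---|---|---|---|---|---|
| $\mathcal M_{0,5}$ | $1/3$ | $-10/3$ | $0$ | $-3$ | $1-5+1$ |
| $\mathcal M_{0,7}$ | $44/45$ | $-469/45$ | $2450/45$ | $45$ | $1-42+127-42+1$ |

Deeper strata contribute zero in these examples. Thus the $L^2$ signature differs in general from $\int_M\mathbf L$, and the crossings of divisors do contribute.

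## 7. The Weyl law

**Lemma 4.** *There is $c>0$ with the following properties.*

1. *The ball of radius $c\rho(x)^3$ about any $x\in\mathcal T$, rescaled to unit size, has coordinates in which the metric is uniformly Euclidean and uniformly bounded in every $C^m$. It maps to $M$ with bounded multiplicity.*
2. *Let $\iota(x)$ be the largest radius, at most $c\rho(x)^3$, for which the ball about $x$ maps injectively to $M$. Then $\int_M\iota^{-1}<\infty$.*

*Proof.* We use McMullen's primitive of the WP form, as in [BMW]. Let $\mathsf p(X,Y)$ be the projective structure on $X$ given by the quasi-Fuchsian group with conformal boundary $X\sqcup Y$. The cotangent vector $\mathsf p(X,Y)-\mathsf p(X,Y_0)$ is holomorphic in $(X,Y)$ and uniformly bounded in the Teichmüller norm. Its restriction to $Y=\overline X$ is a primitive of a constant multiple of the WP form [Mc].

In linearly normalized Bers coordinates centred at $x$, the space $\mathcal T$ lies between two balls of fixed radii. The Teichmüller metric is therefore uniformly Euclidean on a fixed smaller ball. Cauchy's estimates then bound all derivatives of the WP coefficients near the centre, uniformly in $x$.

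At $x$, the Teichmüller norm is at most $C\rho^{-1}$ times the WP norm [W2]. So in linear coordinates that are WP-orthonormal at $x$, the $m$th derivatives of the metric are
$$O(\rho^{-2-m})=O(\rho^{-3m}),\qquad m\ge1 .$$
This gives the coordinate bounds in (1).

Now work in a chart of §2, with finite group $G$. On a ball of radius $c\rho^3$, each $\theta_j=\arg z_j$ varies by less than $\pi$. The ball thus embeds in the punctured chart, and its multiplicity over $M$ is at most $|G|$.

By (6), the map $\Phi=(t_j^{-3/2}e^{i\theta_j},y_\mu)$ into $\mathbb C^d$ is Lipschitz. It is also $G$-equivariant. Hence
$$\iota^{-1}\le C\Big(\rho^{-3}+\sum_h|\Phi-h\Phi|^{-1}\Big),$$
where the sum is over the $h\in G$ that act nontrivially.

In the coordinates $\Phi$, the volume form is comparable to $\prod_j|\Phi_j|^{-2/3}$ times Lebesgue measure, and $\rho^{-3}\le C(1+\sum_j|\Phi_j|^{-1})$. Each singular term is therefore bounded by the reciprocal of the modulus of a nonzero complex linear form in $\Phi$. Such a term is integrable, because $\int_{|w|<1}|w-w_0|^{-1}|w|^{-2/3}\,dA(w)$ is bounded uniformly in $w_0$. ∎

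*Proof of the Weyl law.* Fix the form degree, take $\lambda$ large, and put
$$\delta=\lambda^{-1/3},\qquad M_>=\{\rho>\delta\},\qquad M_<=\{\rho<3\delta\}.$$
Let $\mathcal N_>$ and $\mathcal N_<$ be the Dirichlet counting functions of these regions. A quadratic partition of unity subordinate to them has gradients $O(\delta^{-1})$, so the localization error in the quadratic form is $O(\lambda^{2/3})$. The min–max principle gives
$$\mathcal N_>(\lambda)\le\mathcal N(\lambda)\le\mathcal N_>(\lambda+1)+\mathcal N_<(\lambda+1).\tag{13}$$

*The thin region.* By (7) and (8), $\|\nabla u\|^2\le C(\|Du\|^2+\|u\|^2)$. Min–max and Kato's semigroup domination [HSU] then bound $\mathcal N_<(\lambda+1)$ by a constant times the scalar Dirichlet heat trace of $M_<$ at time $\lambda^{-2}$.

Localize once more, with gradients $O(\delta^{-1})$, and apply (6) and min–max. This reduces the estimate to finitely many products of $d$ surfaces. Each factor is a disc or a horn $\{r<r_0\}$ with metric $dr^2+r^6d\theta^2$, and at least one factor is a horn with $r_0=O(\delta)$.

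On the $m$th Fourier mode, the horn Laplacian is unitarily equivalent to
$$-\partial_r^2+\tfrac34r^{-2}+m^2r^{-6}\ \ge\ -\partial_r^2+m^2r_0^{-6}.$$
Its heat trace at times comparable to $\lambda^{-2}$ is therefore at most $Cr_0\lambda(1+r_0^3\lambda)$. This is $O(\lambda^{2/3})$ for the small horn, and each other factor contributes $O(\lambda^2)$. Hence
$$\mathcal N_<(\lambda+1)=O(\lambda^{2d-4/3}).$$

*The thick region.* For $\mu\in\{\lambda,\lambda+1\}$, let $e(x,\mu)$ be the pointwise trace of the Dirichlet spectral projector of $M_>$ onto eigenvalues at most $\mu^2$.

We use Hörmander's local Weyl law [Hö, §§17.4–17.5]. At the centre of an interior unit ball on which a Laplace-type operator has uniformly controlled coefficients, the spectral function equals its Euclidean value up to $O(\mu^{2d-1})$, uniformly for $\mu\ge1$. The proof, by the Hadamard parametrix and finite propagation speed, applies equally to bundles. Rescaling by $\iota(x)$ gives
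$$e(x,\mu)=\binom dq\frac{\operatorname{rk}E}{(4\pi)^d\,d!}\,\mu^{2d}+O\Big(\frac{\lambda^{2d-1}}{\iota(x)}\Big)\qquad\text{if }\rho(x)>2\delta\text{ and }\iota(x)\ge\lambda^{-1}.$$
By Lemma 4, the error integrates to $O(\lambda^{2d-1})$.

The excluded set has volume $O(\delta^4)+O(\lambda^{-1})=O(\lambda^{-1})$, by (6) and Chebyshev's inequality. It remains to show that $e(x,\mu)\le C\lambda^{2d}$ throughout $M_>$.

On $M_>$, the potential in (7) is at least $-C\delta^{-2}\ge-C\lambda^2$. Semigroup domination bounds $e(x,\mu)$ by a constant times the scalar heat kernel $p_{\lambda^{-2}}(x,x)$ of $M$. This is $O(\lambda^{2d})$ by the parabolic mean value inequality on the ball of radius $c/\lambda\le c\rho(x)^3$, to which Lemma 4(1) applies.

Substituting these estimates in (13) completes the proof of Theorem A. ∎
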